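# Bridgeland's conjecture for K3 surfaces of Picard rank two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Bridgeland's conjecture on the group of derived autoequivalences for every complex projective K3 surface of Picard rank at most two. We also prove it in any rank when the algebraic Mukai lattice contains no root system $A_2$. The proof minimizes the mass of an object on a CAT(0) completion of the period domain.

## 1. Introduction

Let $X$ be a complex projective K3 surface of Picard rank $\rho$. For general $X$ with $\rho\le2$, Nikulin [N1] determined which two-dimensional moduli spaces of sheaves on $X$ are isomorphic to $X$. He later asked for generators and relations for the resulting self-correspondences [N2]. Such correspondences come from autoequivalences of $\mathcal D=D^b(X)$, so the underlying problem is to determine $\operatorname{Aut}\mathcal D$.

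By work of Mukai, Orlov and others, completed in [HMS2], its image in cohomology is the group $\operatorname{Aut}^+H^*(X,\mathbb Z)$ of orientation-preserving Hodge isometries. Bridgeland's conjecture describes the kernel.

Let $N=\mathbb Z\oplus\operatorname{NS}(X)\oplus\mathbb Z$, with the Mukai pairing $(\ ,\ )$. A *root* is a vector of square $-2$. Let $\mathcal P^+\subset N_{\mathbb C}$ be the standard component of the set of vectors whose real and imaginary parts span a positive plane. Let $\mathcal P_0^+\subset\mathcal P^+$ be the complement of the root hyperplanes.

Bridgeland [Br, Theorem 1.1] constructed a component $\operatorname{Stab}^\dagger$ of the space of stability conditions which is a normal covering of $\mathcal P_0^+$. The deck group consists of the cohomologically trivial autoequivalences preserving this component. He conjectured that $\operatorname{Stab}^\dagger$ is simply connected and preserved by all autoequivalences [Br, Conjecture 1.2].

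**Previous results.** Bayer and Bridgeland [BB] proved the conjecture for $\rho=1$. Analogues are known for generic twisted and generic non-algebraic K3 surfaces [HMS1] and for Kleinian singularities [IUU, BT]. To my knowledge, the conjecture was not known for any projective K3 surface with $\rho\ge2$.

**Theorem 1.** *Suppose that either*

* *(a) $\rho\le2$, or*
* *(b) no two roots of $N$ have product $1$.*

*Then $\operatorname{Stab}^\dagger$ is contractible and is preserved by every autoequivalence. Hence there is an exact sequence*
$$1\to\pi_1(\mathcal P_0^+)\to\operatorname{Aut}\mathcal D\to\operatorname{Aut}^+H^*(X,\mathbb Z)\to1 .$$

Condition (b) holds if $4\mid L^2$ for all $L\in\operatorname{NS}(X)$. Indeed, every root $(r,L,s)$ then has $r,s$ odd, so products of roots are even. This gives examples of every rank up to $10$, including very general $(2,2,2)$-surfaces and the K3 covers of very general Enriques surfaces. I do not settle the remaining case, where $\rho\ge3$ and $N$ contains $A_2$.

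**Corollary 2.** *Under (a) or (b), $\operatorname{Aut}\mathcal D$ has a finite-index subgroup with a finite classifying space. In particular it is finitely presented.*

*Proof.* Choose a torsion-free finite-index subgroup $\Gamma\subset\operatorname{Aut}^+H^*(X,\mathbb Z)$ acting trivially on the transcendental lattice. By Theorem 1 its preimage has classifying space $\Gamma\backslash\mathcal P_0^+$. By Baily–Borel this is a $\mathrm{GL}_2^+(\mathbb R)$-bundle over a smooth quasi-projective variety. ∎

**Method.** Bayer and Bridgeland decrease the phase width of a skyscraper sheaf. We use the mass of an object instead. A spectral sequence form of Mukai's lemma [Mu, HMS1] controls its critical points. The main work is at the boundary, where spherical objects become massless. Mass functions and massless boundaries are studied in [BDL, BPPW]. The CAT(0) geometry we use is due to Allcock, Charney–Davis and Panov–Petrunin.

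## 2. Preliminaries

Write $\chi=-(\ ,\ )$, and $\langle a,b\rangle=\operatorname{Re}(a,\bar b)$ on $N_{\mathbb C}$. Inside a pairing, an object stands for its Mukai vector. Put $e(E,F)=\sum_k\dim\operatorname{Hom}^k(E,F)$. Filtrations and cones are taken in dg enhancements.

### 2.1 Mass

A stability condition $\sigma$ has central charge $Z=(\Omega,\cdot)$. We use three standard facts.

* **(F1)** A stability condition with the support property in which all $\mathcal O_x$ are stable of the same phase lies in $\operatorname{Stab}^\dagger$ [Br, §§10–11].
* **(F2)** For $\sigma\in\operatorname{Stab}^\dagger$, every root is the class of a $\sigma$-semistable object [BM, §6].
* **(F3)** Fix $E$ and $\sigma$. For $\sigma'$ near $\sigma$, the Harder–Narasimhan (HN) filtration of $E$ for $\sigma'$ refines the one for $\sigma$. The $\sigma'$-stable factors of the $\sigma$-HN factor of phase $\phi$ are $\sigma$-semistable of phase $\phi$ [BB, §2].

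Let the stable factors of $E$, listed with multiplicity, have classes $v_i$ and phases $\phi_i$. Then $v_i^2\ge-2$. Put
$$m_\sigma(E)=\sum|Z(v_i)|,\qquad w_\sigma(E)=\sum e^{i\pi\phi_i}v_i .$$
By (F3) and the triangle inequality, for $\sigma'$ near $\sigma$,
$$\langle\Omega',w_\sigma(E)\rangle\le m_{\sigma'}(E)\le\sum|Z'(v_i)|,\tag{2.1}$$
with equality at $\sigma'=\sigma$. So the mass $m$ is locally convex and differentiable in $\Omega$, with differential $\langle\cdot,w\rangle$.

### 2.2 Filtered complexes

Let $C$ be a complex with a finite decreasing filtration $C^{\ge a}$, $a\in\mathbb R$, and finite-dimensional groups $H^k(\operatorname{gr}^aC)$. A basis vector of $H^k(\operatorname{gr}^aC)$ is a *generator of degree* $k+a$.

Up to filtered quasi-isomorphism, $C$ is a sum of *points* and *bars*. A point is one generator, which survives to $H^*(C)$. A bar is a cancelling pair of generators, whose degrees $d,d'$ satisfy $d'>d+1$.

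For a linear map $f:A\to B$ put $\nu(f)=\dim A+\dim B-\operatorname{rk}f$. This does not increase when $A$ is replaced by a subspace or $B$ by a quotient. For generic $s$, consider the connecting map
$$\partial:\ Q_s(C)=\bigoplus_kH^k(C/C^{\ge s-k})\longrightarrow F_s(C)=\bigoplus_kH^{k+1}(C^{\ge s-k}).$$
The space $Q_s$ vanishes if all degrees exceed $s$, and $F_s$ vanishes if all degrees are less than $s+1$. The number $\nu_s(C)=\nu(\partial)$ counts the points of degree outside $(s,s+1)$ and the bars with $d<s$ and $d'>s+1$.

Put $\operatorname{sg}_s(d)=(-1)^{\lceil d-s\rceil}$, so that
$$\int_0^1\tfrac\pi2\sin(\pi s)\operatorname{sg}_s(d)\,ds=\cos\pi d .$$
If all degrees lie in $[0,2]$ and $0<s<1$, checking points and bars gives
$$\dim H^*(C)+\sum_{\rm generators}\operatorname{sg}_s(d)=2\nu_s(C).\tag{2.2}$$

The HN filtrations of $E$ and $F$ filter $C=R\operatorname{Hom}(E,F)$. For factors of phases $\phi$ and $\psi$, the space $\operatorname{Hom}^k(E_\phi,F_\psi)$ has degree $k+\psi-\phi$. If it is nonzero, this degree lies in $[0,2]$ by semistability and Serre duality. Integrating (2.2) gives
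$$e(E,F)-\langle w(E),w(F)\rangle=\int_0^1\pi\sin(\pi s)\,\nu_s(C)\,ds\ \ge0.\tag{2.3}$$

### 2.3 The completed period domain

Let $\mathbb D=\mathcal P^+/\mathrm{GL}_2^+(\mathbb R)$ be the symmetric space of positive planes $P\subset N_{\mathbb R}$. Its tangent space at $P$ is $P^\perp_{\mathbb C}$, with $|W|^2=-\langle W,W\rangle$. Let $\mathbb D_0$ be the complement of the root hyperplanes, $\widetilde{\mathbb D}_0$ its universal cover, and $\widehat{\mathbb D}$ the metric completion of $\widetilde{\mathbb D}_0$.

Let $R$ be the real span of the roots orthogonal to $P$. Under (a) or (b), these roots form either a system $A_1^k$ with $k\ge0$, or a system $A_2$ with $R=P^\perp$. In the first case we call the point *orthogonal*.

Let $K$ be the completed universal cover of $R_{\mathbb C}$ minus its root hyperplanes. This cone is CAT(0). For $A_1^k$ it is a product of cones of infinite angle, and for $A_2$ see [PP, Corollary 1.3].

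The local hyperplane complements are aspherical. They are also $\pi_1$-injective in $\mathbb D_0$, because $\mathbb D$ minus the hyperplanes through $P$ retracts radially onto the local complement. So the tangent cones of $\widehat{\mathbb D}$ are products of $K$ with Euclidean spaces. By Allcock's theorem [Al, Theorem 1.3], these conditions imply that $\widehat{\mathbb D}$ is CAT(0) and $\widetilde{\mathbb D}_0$ is contractible.

A geodesic of $\widehat{\mathbb D}$ is radial near each of its points. It is therefore a finite concatenation of lifts of geodesics of $\mathbb D$. At each junction, its two directions form a geodesic in the tangent cone.

The space $\widetilde{\mathbb D}_0$ covers $\operatorname{Stab}^\dagger/\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$. Taking $\Omega=x+iy$ with $x,y$ orthonormal makes $m$ a function on $\widetilde{\mathbb D}_0$. Along a unit-speed geodesic we can choose the frame so that $x''=a^2x$ and $y''=b^2y$, with $a^2+b^2=1$. By (2.1) and Cauchy–Schwarz, in the sense of distributions,
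$$m''\ge\sum_i|Z(v_i)|(a^2\cos^2\pi\phi_i+b^2\sin^2\pi\phi_i)\ge\frac1m\min_{x\in P,\ x^2=1}\Big(\sum_i|(x,v_i)|\Big)^2.\tag{2.4}$$

## 3. The mass near the boundary

Fix any $\Omega_0\in\mathcal P^+$, with $Z_0=(\Omega_0,\cdot)$, root space $R$ and cone $K$. For a small ball $B$ about $\Omega_0$, let $U$ be the universal cover of $B\cap\mathcal P_0^+$. A *limit point* $p$ over $\Omega_0$ is the germ of a lift $U\to\operatorname{Stab}^\dagger$. Points of $\widehat{\mathbb D}$, with a choice of frame, give limit points.

The completion of $U$ is a neighbourhood of the vertex of $R^\perp_{\mathbb C}\times K$, and its points are again limit points. We write $W$ both for a point of this cone and for its image $\Omega-\Omega_0$.

Call a nonzero class $v$ with $v^2\ge-2$ *light* if $Z_0(v)=0$, and *heavy* otherwise. The light classes are the roots in $R$. Heavy classes satisfy $|Z_0(v)|\ge\kappa\|v\|$ for some $\kappa>0$.

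Given $\bar m$, choose $B$ so that the following hold for all $\Omega\in B$.

1. Every heavy $v$ satisfies $|Z(v)-Z_0(v)|\le\frac14|Z_0(v)|$.
2. Every light class has smaller $|Z|$ than every heavy class.
3. If two heavy classes with $|Z_0|\le2\bar m$ have the same $\arg Z$, they have the same $\arg Z_0$.

The *limit phase* of a heavy stable object is the phase of $Z_0$ nearest to its actual phase.

**Lemma 3.1.** *Suppose the heavy factors of $E$ satisfy $\sum|Z_0(v_i)|\le\bar m$ at one point of $U$. Then the following are constant on $U$:*

* *this sum, which we call $m(p)$;*
* *for each $\psi$, the total class modulo $R$ of the heavy factors of limit phase $\psi$;*
* *for any exact functor $\mathsf T$ killing all light stable objects, the filtration of $\mathsf T(E)$ by limit phases, up to isomorphism.*

*Proof.* Let $\sigma'$ be near $\sigma$ as in (F3), and suppose the bound holds at one of them. By 2, a light $\sigma'$-factor has only light $\sigma$-factors. By 1, the heavy $\sigma$-factors then have total $|Z_0|$ at most $\frac53\bar m$. By 3, those of equal phase have equal limit phase.

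So each heavy $\sigma'$-factor is built from light $\sigma$-factors and heavy $\sigma$-factors of its own limit phase. All three data therefore agree at $\sigma$ and $\sigma'$. Since $U$ is connected, they are constant. ∎

In particular, the heavy factors are bounded in number and class. Consider $\mu(t)=m(tW)$ on a ray in $U$. It is convex. The light terms in the upper bound (2.1) are linear in $t$, so $\mu''\le C\|W\|^2$ with $C$ independent of the ray. Moreover $\mu-t\mu'=\langle\Omega_0,w\rangle\to m(p)$ as $t\to0$.

Thus $\mu(t)\to m(p)$. The homogeneous function $h(W)=\mu'(0^+)$ satisfies
$$0\le m(W)-m(p)-h(W)\le C\|W\|^2,\qquad h(W)\ge-C\|W\|,\tag{3.1}$$
where the last bound holds because light factors contribute positively to $\mu'$. Boundary values of $m$ are limits along rays, so (3.1) extends to the completion of $U$. In particular $m$ is lower semicontinuous. On the interior of the cone, $h$ is locally convex, hence continuous.

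Call $W$ *generic* if the phases of non-proportional light roots differ modulo $1$ from each other and from the limit phases of $E$. For such $W$ and small $t$, group the heavy HN factors at $tW$ by limit phase. This gives the *limit filtration*, with pieces $E_\psi$. Light pieces keep their actual phases.

This filtration is independent of small $t$ and of the $R^\perp$-component of $W$, because no factor crosses the gaps between groups. With $w_0=\sum e^{i\pi\psi}v(E_\psi)$ we have
$$h(W)=\langle W,w_0\rangle.\tag{3.2}$$
By Lemma 3.1, the projection $w^\perp$ of $w_0$ to $R_{\mathbb C}^\perp$ depends only on $p$. The degree bounds persist in the limit, so (2.3) holds for the limit filtration.

## 4. Orthogonal points

Let $p$ be orthogonal, with light roots $\pm\delta_1,\dots,\pm\delta_k$. By (F2) and condition 2, the light stable objects are the shifts of spherical objects $S_j$ of class $\delta_j$, which are stable throughout $U$. Making two phases equal shows that $\operatorname{Hom}^*(S_i,S_j)=0$ for $i\ne j$. Write
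$$W=W^\perp-\tfrac12\sum r_je^{i\pi\theta_j}\delta_j,$$
where $r_j\ge0$ and $\theta_j\in\mathbb R$ is the phase of $S_j$.

**Proposition 4.1.** *For every object $E$ there are continuous functions $h_j:\mathbb R\to\mathbb R$ with*
$$h(W)=\langle W^\perp,w^\perp\rangle+\sum r_jh_j(\theta_j).$$
*They have the following properties.*

1. *If $|\theta-\theta'|\ge1$, then $h_j(\theta)+h_j(\theta')\ge0$.*
2. *If all $h_j$ are nonnegative, then $\langle w^\perp,w^\perp\rangle\le e(E,E)$.*

### 4.1 Modules over the endomorphisms of a spherical object

Let $\Lambda=R\operatorname{Hom}(S_j,S_j)\simeq\mathbb C\oplus\mathbb C[-2]$. Koszul duality identifies dg $\Lambda$-modules of finite total cohomology with perfect modules over $\mathbb C[\tau]$, where $\deg\tau=-1$. The trivial module $\mathbb C$ corresponds to $\mathbb C[\tau]$. Killing $\Lambda$ corresponds to inverting $\tau$, and we write $V^\infty$ for the image of $V$. There is a natural triangle
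$$\mathcal L=V'\otimes^L_\Lambda R\operatorname{Hom}_\Lambda(V,\Lambda)\ \to\ \mathcal N=R\operatorname{Hom}_\Lambda(V,V')\ \to\ \mathcal T=R\operatorname{Hom}(V^\infty,V'^\infty).$$

A *marked module* is a module $V$ with a finite real filtration of $V^\infty$. Let $r(V)$ be the rank of $\operatorname{gr}V^\infty$. For marked modules $V,V'$, let $\mathcal T_{<s}$ be the quotient of the points-and-bars model of $\mathcal T$ by its generators of degree $>s$. Put $\mathcal G_s=\operatorname{fib}(\mathcal N\to\mathcal T_{<s})$ and
$$\lambda(V,V')=\int_0^1\tfrac\pi2\sin(\pi s)\Big(\dim H^*\mathcal G_s-\tfrac12r(V)r(V')\Big)ds .$$

The space $H^*\mathcal T_{<s}$ consists of a canonical quotient of $H^*\mathcal T$ and one further class for each bar containing $s$. The image of $H^*\mathcal N$ lies in the first part. So $\lambda$ is well defined and additive in each variable.

Let $\mathbb C_\theta$ be the trivial module in cohomological degree $0$ and filtration level $\theta+1$.

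**Lemma 4.2.** *For each marked $V$ there are finitely many real numbers $t_l$ such that, for all $V'$,*
$$\lambda(V,V')\ge\sum_l\lambda(\mathbb C_{t_l},V'),\qquad\lambda(V',V)\ge\sum_l\lambda(V',\mathbb C_{t_l}).$$
*Moreover, $\lambda(\mathbb C_\theta,\mathbb C_t)\ge-\frac12\cos\big(\pi\min(|t-\theta|,1)\big)$.*

*Proof.* Over $\mathbb C[\tau]$, split $V$ into its torsion and free parts. Over the graded division ring $\mathbb C[\tau^{\pm1}]$, split $V^\infty$ into points and bars. The free part and the marking give two filtrations of $H^0(V^\infty)$. Choose a basis adapted to both.

This writes $V$ as a sum of a torsion module, a zero module marked by bars, and shifted trivial modules. Changing cohomological degree and level by opposite amounts does not affect $\lambda$. So we may take the last summands to be the modules $\mathbb C_{t_l}$.

A torsion summand has $r=0$ and contributes nonnegatively. For a summand marked by bars, $\mathcal T$ has only bars. They are invariant under translation by $1$, since points and bars over $\mathbb C[\tau^{\pm1}]$ are isomorphic to their shifts. Each of the $rr'$ generators with degree in $(s-1,s)$ is an end of a bar containing $s-1$ or $s$. So at least $rr'/2$ bars contain $s$, and the contribution is again nonnegative.

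For the pair $(\mathbb C_\theta,\mathbb C_t)$ we have $\dim H^*\mathcal G_s=|\lceil t-\theta-s\rceil|$. Integration gives the last assertion. ∎

Call a filtered module $V$ *$\theta$-admissible* if $\operatorname{gr}V$ is a sum of free modules generated in degree $\theta$ and trivial modules with degrees in $(\theta,\theta+2)$. Put $z(V)=\sum e^{i\pi(d-\theta)}$, summed over a basis of $H^*\operatorname{gr}V$.

**Lemma 4.3.** *For $\theta$-admissible $V,V'$,*
$$\int_0^1\pi\sin(\pi s)\,\nu\big(Q_s\mathcal L\to F_s\mathcal N\big)\,ds=\lambda(V,V')+\tfrac12\operatorname{Re}\big(\overline{z(V)}z(V')\big).$$
*Also $\lambda(\mathbb C_\theta,V')=\frac12\operatorname{Re}z(V')$.*

*Proof.* The map $\mathcal L\to\mathcal N$ factors through $\mathcal G_s$. The cone of $\mathcal L\to\mathcal G_s$ has degrees $>s$, and the fibre of $\mathcal G_s\to\mathcal N$ has degrees $<s+1$. Hence $Q_s\mathcal L=Q_s\mathcal G_s$ and $F_s\mathcal G_s=F_s\mathcal N$. The number under the integral is therefore $\nu_s(\mathcal G_s)$.

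We compute $\operatorname{gr}\mathcal G_s$ one pair of summands at a time.

* Two free modules give degrees $0$ and $2$.
* A free source and a trivial target of degree $d'$ give degree $d'-\theta$.
* A trivial source of degree $d$ and a free target give degree $\theta+2-d$.
* Two trivial modules, with $\gamma=d'-d\in(-2,2)$, give those degrees $\gamma-j$ ($j\ge0$) that exceed $s$, and those degrees $\gamma+j$ ($j\ge2$) that are less than $s+1$.

All these degrees lie in $[0,2]$. In the last case the sum of $\operatorname{sg}_s$ is $\frac12(\operatorname{sg}_s(\gamma)-1)$. Altogether,
$$\sum_{\mathcal G_s}\operatorname{sg}_s=\tfrac12\sum_{d,d'}\operatorname{sg}_s(d'-d)-\tfrac12r(V)r(V'),$$
where $d,d'$ run over the generators of the underlying filtered complexes. Insert this in (2.2) and integrate.

If $V=\mathbb C_\theta$, then $z(V)=-1$ and all degrees of $\mathcal G_s$ lie in $(s,s+1)$. So $\nu_s(\mathcal G_s)=0$, which gives the second formula. ∎

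### 4.2 Proof of Proposition 4.1

Put $V_j=R\operatorname{Hom}(S_j,E)$. By Lemma 3.1, limit phases give $V_j$ a marking independent of $W$.

For generic $W$, the limit filtration makes $V_j$ $\theta_j$-admissible. Indeed, light pieces give free modules or zero. A heavy piece gives cohomology in two adjacent cohomological degrees. The $A_\infty$-operations of $\Lambda$ raise degree by at least two, so this module is a sum of trivial ones.

We have $z(V_j)=-e^{-i\pi\theta_j}(\delta_j,w_0)$. So (3.2) and Lemma 4.3 give the formula for $h$, with
$$h_j(\theta)=\lambda(\mathbb C_\theta,V_j).$$
This is continuous, because $\dim H^*\mathcal G_s$ is a step function of $s+\theta$. The formula extends to all $W$ by limits along rays.

*Proof of 1.* Suppose $|\theta-\theta'|\ge1$. For any $t$, the numbers $a=\min(|t-\theta|,1)$ and $a'=\min(|t-\theta'|,1)$ satisfy $a+a'\ge1$. Hence $\cos\pi a+\cos\pi a'\le0$. Now apply Lemma 4.2.

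*Proof of 2.* Fix a generic $W$. Let $\mathcal E=R\operatorname{Hom}(E,E)$, and let $\mathcal L_j,\mathcal N_j$ be the complexes of the pair $(V_j,V_j)$. Serre duality gives $R\operatorname{Hom}_\Lambda(V_j,\Lambda)=R\operatorname{Hom}(E,S_j)$. Composition therefore defines filtered maps
$$\bigoplus\mathcal L_j\to\mathcal E\to\bigoplus\mathcal N_j .$$
They are Serre dual to each other. Their composite is diagonal because the $S_j$ are mutually orthogonal.

We claim that the first map is injective on $H^*\operatorname{gr}$ in degrees $<1$. For a pair of pieces one of which is light, it is an isomorphism. Otherwise we have shifts $A,A'$ of heavy pieces, with limit phases $\psi<\psi'<\psi+1$, and the map is
$$\bigoplus_S\operatorname{Hom}(S,A')\otimes\operatorname{Hom}(A,S)\to\operatorname{Hom}(A,A').\tag{4.1}$$
Here $S$ runs over the light stable objects of phase in $(\psi,\psi')$.

Choose a generic $b$ with $b<\psi<\psi'<b+1$. Keeping $W$ small, increase the phases of these objects $S$ to $b+1$. By Lemma 3.1, the heavy factors of $A,A'$ keep phases near $\psi,\psi'$. No factor leaves $(b,b+1]$ during this motion.

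At the end, $A$ and $A'$ lie in the heart of phases $(b,b+1]$, in which each $S$ is simple. So $A\to\bigoplus S\otimes\operatorname{Hom}(A,S)^*$ is surjective and $\bigoplus S\otimes\operatorname{Hom}(S,A')\to A'$ is injective. Hence (4.1) is injective.

Thus the cone of the first map has degrees $\ge0$. Dually, the fibre of the second has degrees $\le2$. For $0<s<1$ it follows that $\bigoplus Q_s\mathcal L_j\to Q_s\mathcal E$ is injective and $F_s\mathcal E\to\bigoplus F_s\mathcal N_j$ is surjective. By (2.3), Lemma 4.3 and the monotonicity of $\nu$,
$$e(E,E)-\langle w_0,w_0\rangle\ge\sum_j\Big(\lambda(V_j,V_j)+\tfrac12|(\delta_j,w_0)|^2\Big).$$
Equivalently,
$$e(E,E)-\langle w^\perp,w^\perp\rangle\ge\sum_j\lambda(V_j,V_j).$$
By Lemma 4.2, $\lambda(V_j,V_j)\ge\sum_lh_j(t_l)\ge0$. ∎

**Corollary 4.4.** *The mass is continuous and convex along any geodesic consisting of orthogonal points, either in $\widehat{\mathbb D}$ or near the vertex of a cone $K$. A constant lower bound for $(m^2)''$ on interior geodesics holds on these geodesics too.*

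*Proof.* By (3.1) and Proposition 4.1, $m$ is continuous at an orthogonal point along any set where the angles $\theta_j$ stay bounded. A geodesic piece inside a stratum is locally such a limit of interior geodesics. So the assertions hold on each piece, by (2.1) and (2.4).

At a junction, the two directions $W,W'$ form a geodesic in a product cone. Hence $W'^\perp=-W^\perp$ and $r_j'=r_j$, and $|\theta_j-\theta_j'|\ge1$ whenever $r_j>0$. The two outward derivatives therefore satisfy $h(W)+h(W')\ge0$. ∎

## 5. Points of type $A_2$

Let $p\in\widehat{\mathbb D}$ be of type $A_2$. Then $N_{\mathbb R}=P\oplus R$, and the tangent cone is $K$.

**Proposition 5.1.** *Suppose $m(p)^2>8e(E,E)$. Then $h$ takes a negative value on $K$, and any two points where $h<0$ make an angle less than $\pi$.*

We first solve a piecewise linear version of this problem, and then deform to it.

### 5.1 Hearts and chambers

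Rotate the orthonormal frame $\Omega_0=x_0+iy_0$ so that $(y_0,v)\ne0$ for every heavy class $v$, and
$$\sum_{\rm heavy}|(y_0,v_i)|>m(p)/2.\tag{5.1}$$
This is possible because the sum has average $2m(p)/\pi$ over all rotations.

Take a small real $W\in K$ off the root hyperplanes, and let $\mathcal A$ be its heart of phases $(0,1]$. The objects of phase $1$ form a Serre subcategory $\mathcal B$ whose simple objects are light. Their classes lie in an open half-plane and have nonnegative mutual products. By (F2), they are the two simple roots.

So $\mathcal B$ has two simple objects $S_1,S_2$, both spherical, with $e(S_1,S_2)=1$. Their twists $T_1,T_2$ generate a faithful action of the braid group $B_3$ [ST]. We have $T_iS_i=S_i[-1]$, $T_1T_2S_1=S_2$ and $(T_1T_2)^3S_i=S_i[-2]$. The two nonsplit extensions $T_1S_2$ and $T_2S_1$ are injective in $\mathcal B$. So an object of $\mathcal B$ has length at most twice that of its socle.

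Let $S$ be a simple spherical object of a heart. The twist $T_S$ carries this heart to its tilt at the torsion class of sums of $S$. Dually, $T_S^{-1}$ gives the opposite tilt. For an object $F$, let $M=\bigoplus_kH^k(F)$ be its total cohomology and put $u(F)=v(M)$. The two tilts change $u$ to
$$u-2\hom(S,M)\,v(S),\qquad u-2\hom(M,S)\,v(S).\tag{5.2}$$

The walls where a root has real central charge cut $K$ into closed chambers $K_\beta$, indexed in the usual way by $\beta\in B_3$. The chamber $K_\beta$ maps isometrically onto $\{\operatorname{Im}(W,\beta S_i)\ge0,\ i=1,2\}$.

For a fixed object and small $W$ in the interior of $K_\beta$, the truncations at integer phases are those of $\beta\mathcal A$. To see this, note that heavy factors never have integer phase. The statement holds for $\beta=1$. If it holds for $\beta$, then each $\beta S_i$ is stable there, since its factors have positive classes summing to a simple root. Crossing the wall of $\beta S_i$ changes the truncations by the corresponding tilt, which proves the statement by induction.

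Let $u_\beta$ be $u(E)$ for the heart $\beta\mathcal A$. Define
$$\ell(W)=(\operatorname{Im}W,u_\beta)\qquad(W\in K_\beta).$$
By (5.2) this is well defined on $K$. Light factors contribute nonnegatively, so $\ell\ge-C|W|$. Any chamber can serve as the base chamber $K_1$.

**Lemma 5.2.** *The function $\ell$ takes a negative value.*

*Proof.* Suppose not. Then the $R$-component of each $u_\beta$ is $a_1v(\beta S_1)+a_2v(\beta S_2)$, with $a_i\in\frac13\mathbb Z_{\ge0}$. Choose a chamber minimizing $a_1+a_2$, and take it as the base chamber.

Write $M=M'\oplus S_1^{c_1}\oplus S_2^{c_2}$, compatibly with the grading, where $M'$ has no summand $S_i$. Put
$$s_i=\hom(S_i,M'),\qquad t_i=\hom(M',S_i),\qquad 2\mu_i=\chi(S_i,M')\le s_i+t_i .$$
Minimality under the simple tilts (5.2) gives
$$s_i,\,t_i\ge\mu_i-c_{3-i}/2.\tag{5.3}$$

Moving all light phases up through $1$ replaces $u$ by $u-2v(M_1)$, where $M_1\subset M$ is the maximal subobject in $\mathcal B$. It also negates the simple roots. Minimality therefore gives
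$$a_1+a_2\le\operatorname{length}M_1\le2(s_1+s_2)+c_1+c_2 .$$
Since $a_1+a_2=2(\mu_1+\mu_2)+c_1+c_2$, this and its dual give
$$s_1+s_2\ge\mu_1+\mu_2,\qquad t_1+t_2\ge\mu_1+\mu_2.\tag{5.4}$$

Apply (2.2), with $s=\frac12$, to the cohomology filtration of $E$. It gives $e(E,E)-(u,u)=2\nu(\partial)$. Here $\partial:\operatorname{End}M\to\operatorname{Ext}^2(M,M)$ is the graded commutator with the connecting class of $E$.

Let $I\subset\operatorname{End}M$ and $I'\subset\operatorname{End}M'$ consist of the maps factoring through sums of the $S_i$. Since $M'$ has no summand $S_i$, we have $II'=I'I=0$. So $\partial I$ annihilates $I'$ under Serre duality, and
$$\nu(\partial)\ge\dim I+\dim I'=\sum_i\big[(s_i+c_i)(t_i+c_i)+s_it_i\big].$$

We claim that this is at least $\frac12|u_R|^2$. After expanding, the claim reads
$$\sum_i\big[2s_it_i+c_i(s_i+t_i)\big]+c_1c_2\ \ge\ \tfrac43(\mu_1^2+\mu_1\mu_2+\mu_2^2)+2\sum_ic_i\mu_i.\tag{5.5}$$
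Since $a_i\ge0$, increasing the $\mu_i$ does not decrease the right side.

Put $d_i=\max(0,\mu_i-\min(s_i,t_i))$. Then $c_{3-i}\ge2d_i$ by (5.3), and $\max(s_2,t_2)\ge\mu_2+d_1$ by (5.4). If $\mu_i\ge0$, then $d_i\le\mu_i$ and $s_it_i\ge\mu_i^2-d_i^2$. Up to symmetry there are three cases.

* Suppose $\mu_1,\mu_2\ge0$ and $d_1\ge d_2$. Then $s_2+t_2\ge2\mu_2+d_1-d_2$. The difference of the two sides of (5.5) is at least $-2d_1^2-2d_2^2+c_2(d_1-d_2)+c_1c_2\ge2d_2(d_1-d_2)\ge0$.
* Suppose $\mu_2<0\le\mu_1$. Increase $\mu_2$ to $\max(\mu_2,-d_1)$. Then the quadratic term is at most $\frac43\mu_1^2$, and $s_2+t_2\ge2\mu_2+d_1$. The difference is at least $c_2d_1-2d_1^2\ge0$.
* Suppose both are negative. Increase them to $0$, where the right side vanishes.

This proves the claim. Hence $e(E,E)\ge(u_P,u_P)\ge(y_0,u)^2>m(p)^2/4$ by (5.1), a contradiction. ∎

### 5.2 An inequality for braids

Call $y\in R$ *dominant* if $(y,S_1),(y,S_2)\ge0$.

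**Lemma 5.3.** *Each $\beta\in B_3$ has integers $n_{ij}\ge0$ with the following properties.*

1. *Let $F$ have total $\mathcal A$-cohomology $M$. Let $S\in\{S_1,S_2\}$ and $0\le\mu\le\min(\hom(S,M),\hom(M,S))$. Put $\tilde u=u(F)-\mu v(S)$. Then for dominant $y$,*
$$(y,u(\beta F))\ge(y,\tilde u)+\sum n_{ij}(y,S_i)(S_j,\tilde u).$$
2. *If all $n_{ij}$ vanish, then $\beta=1$. If $n_{11}=0$, then $\beta$ is a power of $T_2$, and symmetrically.*

*Proof.* On $X\times X$, let $\mathcal K_{ij}=S_j^\vee\boxtimes S_i[1]$, the kernel of $R\operatorname{Hom}(S_j,-)\otimes S_i[1]$. We have
$$\operatorname{Hom}^k(\mathcal K_{ij},\mathcal O_\Delta)=\operatorname{Hom}^{k-1}(S_i,S_j),\qquad\operatorname{Hom}^k(\mathcal O_\Delta,\mathcal K_{ij})=\operatorname{Hom}^{3-k}(S_i,S_j)^*.$$
Together with Künneth, this shows that the only maps of degree $\le0$ among $\mathcal O_\Delta$ and the $\mathcal K_{ij}$ are scalars. These objects are therefore the simple objects of a bounded heart in the triangulated category they generate [BBD, 1.3.13–14].

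The kernel of $\beta$ is obtained from $\mathcal O_\Delta$ by taking cones with shifts of the $\mathcal K_{ij}$. Let $G_r$ be its cohomology objects for this heart. Then $\mathcal O_\Delta$ occurs exactly once as a composition factor, in $G_0$. Let $n_{ij}$ be the total multiplicity of $\mathcal K_{ij}$.

*Proof of 1.* As a functor, $G_r$ sends $\mathcal A$ to complexes with cohomology in degrees $-1,0,1$, and $H^{\pm1}G_r$ take values in $\mathcal B$. Filter $\beta F$ by the product of the filtrations of the kernel and of $F$. The pieces are
$$\operatorname{gr}_q=\bigoplus_{r+k=q}G_r(H^kF)[-q].$$
A differential raises cohomological degree by $1$ and lowers $q$. It therefore cannot start or end at $H^q(\operatorname{gr}_q)$. So $H^q(\operatorname{gr}_q)$ is a subquotient of $H^q(\beta F)$, and the remaining subquotients lie in $\mathcal B$. Hence
$$(y,u(\beta F))\ge\sum_r(y,H^0G_rM).$$

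The functor $H^{-1}G_r$ is left exact and $H^1G_r$ is right exact. Since $M$ has at least $\mu$ copies of $S$ as a subobject and as a quotient,
$$\begin{aligned}(y,H^0G_rM)&=(y,G_rM)+(y,H^{-1}G_rM)+(y,H^1G_rM)\\&\ge(y,G_rM)+\mu\big[(y,H^{-1}G_rS)+(y,H^1G_rS)\big]\\&\ge(y,G_rM)-\mu(y,G_rS).\end{aligned}$$
Summing over $r$ proves 1.

*Proof of 2.* The first assertion follows from faithfulness. Suppose $n_{11}=0$. This remains true for $\beta T_2^k$, because composing with $T_2^{\pm1}$ changes only the multiplicities of the $\mathcal K_{i2}$.

Choose $k$ so that the total cohomology of $F=(\beta T_2^k)^{-1}S_2$ has minimal length. By (5.2), part 1 applies with $S=S_2$ and $\mu=\max(0,\frac12\chi(S_2,u(F)))$. Then $(S_2,\tilde u)\ge0$.

Take $y$ with $(y,S_1)=1$ and $(y,S_2)=0$. Part 1, for $\beta T_2^k$, gives $0\ge(y,u(F))$. So all composition factors of $F$ are $S_2$. Being spherical, $F$ is a shift of $S_2$.

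Thus $\beta$ commutes with $T_2$. The centralizer of $T_2$ in $B_3$ is generated by $T_2$ and $(T_1T_2)^3$. So we may assume $\beta=(T_1T_2)^{3l}$. Since $n_{11}=0$, we have $(y,H^0G_0S_1)\ge(y,G_0S_1)\ge1$. But $H^0G_0S_1$ is a subquotient of $H^0(S_1[-2l])$. Hence $l=0$. ∎

**Lemma 5.4.** *For $a>0$, any two purely imaginary unit points of $K$ with $\ell\le-a$ are joined by a path of such points.*

*Proof.* Let $y_\beta$ be the nearest-point projection of the $R$-component of $u_\beta$ onto the cone $\{y:(y,\beta S_i)\ge0\}$. Suppose $\ell$ is negative somewhere on $K_\beta$. Then $y_\beta\ne0$, and on the arc of purely imaginary unit points $\ell$ decreases towards $iy_\beta/|y_\beta|$. Its value there is $-|y_\beta|$.

Write $(u_\beta)_R=y_\beta+\mu v(S)$. Here either $\mu=0$, or $\mu>0$ and $S$ is the simple object $\beta S_i$ orthogonal to $y_\beta$. Call the chamber *terminal* if $\mu\le\min(\hom(S,M),\hom(M,S))$.

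If it is not terminal, perform the tilt at $S$ whose Hom space has dimension less than $\mu$. The new chamber still contains $iy_\beta$. By (5.2), either $|y_\beta|$ increases, or $y_\beta$ is unchanged and $\mu\in\frac12\mathbb Z_{\ge0}$ decreases. The numbers $|y_\beta|^2\in\frac16\mathbb Z$ are bounded. So we reach a terminal chamber along a path on which $\ell$ does not increase.

It remains to show that all terminal chambers give the same point. Take two of them, $K_1$ and $K_{\beta^{-1}}$, with $|y_{\beta^{-1}}|\ge|y_1|$. Put $y=\beta y_{\beta^{-1}}$, which is dominant. Lemma 5.3 gives
$$-|y|^2\ge-\chi(y,y_1)+\sum n_{ij}(y,S_i)(y_1,S_j).$$
By Cauchy–Schwarz, $y=y_1$ and the sum vanishes. If $y$ is regular, then $\beta=1$. Otherwise, say $(y,S_2)=0$. Then $n_{11}=0$, so $\beta$ is a power of $T_2$. In both cases the two points of $K$ coincide. ∎

### 5.3 Proof of Proposition 5.1

For $0<\epsilon\le1$, put $g_\epsilon(a+ib)=\epsilon a+ib$. This acts on stability conditions without changing stable objects, and on $K$ preserving each chamber. Let $h_\epsilon:K\to\mathbb R$ be the function $h$ of the limit point $g_\epsilon p$.

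By (3.1), $h_\epsilon$ is the uniform limit on bounded sets of the functions
$$m_t(W)=\big(m(tW)-m(g_\epsilon p)\big)/t .$$
So it is lower semicontinuous. By Section 4, it is convex along geodesics missing the vertex. Away from the vertex, it is continuous on each stratum and on each closed chamber.

For generic $W$, formula (3.2) reads
$$h_\epsilon(g_\epsilon W)=\sum_{\rm light}|(g_\epsilon W,E_\psi)|+\sum_{\rm heavy}\operatorname{Re}\big(\bar\zeta_\psi\,(g_\epsilon W,E_\psi)\big),\qquad\zeta_\psi=\frac{g_\epsilon e^{i\pi\psi}}{|g_\epsilon e^{i\pi\psi}|}.$$
The heavy classes are bounded, and $\zeta_\psi=\pm i+O(\epsilon)$. In a fixed chamber the light classes are bounded too. Where $h_\epsilon<0$, the light sum is bounded by the absolute value of the heavy sum. We obtain the following estimates.

* **(i)** $h_\epsilon\ge-C|W|$ and $h_\epsilon\ge\ell-C\epsilon|W|$. For purely imaginary $W$, also $h_\epsilon\le\ell+C\epsilon|W|$.
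* **(ii)** Let $\epsilon,\epsilon'\ge\epsilon_0$, and let $W$ be a unit point with $h_\epsilon(W)<0$. Then $W'=g_{\epsilon'/\epsilon}W$ is within $C'|\epsilon-\epsilon'|$ of $W$, and $h_{\epsilon'}(W')\le h_\epsilon(W)+C'|\epsilon-\epsilon'|$. Here $C'$ depends on $\epsilon_0$ but not on $W$.
* **(iii)** If two unit points with $h_\epsilon\le-a<0$ make an angle $\alpha<\pi$, then $\cos(\alpha/2)\ge a/C$. This follows from convexity and (i) at their midpoint.

By (iii) and continuity of angles along segments, making an angle less than $\pi$ is an equivalence relation on $\{h_\epsilon<0\}$. Call its classes *wells*. They are convex. We must show that $h_1$ has exactly one well.

Define $c>0$ by $c^2=m(p)^2/8-e(E,E)$. We claim that every well of $h_\epsilon$ contains a unit point with $h_\epsilon\le-c$.

Since $K$ is complete and CAT(0), the strongly convex function $h_\epsilon+\frac12|W|^2$ attains its minimum on the well, at some $W_*\ne0$. This is a local minimum on $K$, and $h_\epsilon(W_*)=-|W_*|^2$ by homogeneity. Minimizing on a small ball about $W_*$ gives local minima $W_t\to W_*$ of $m_t+\frac12|W|^2$.

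Apply Proposition 4.1 at the orthogonal point $tW_t$. Minimality says that its functions $h_j$ are nonnegative and that its vector $w^\perp$ has $R$-component $W_t$. Therefore
$$\langle w_P^\perp,w_P^\perp\rangle-|W_t|^2\le e(E,E).$$
By Lemma 3.1, $w_P^\perp$ tends to the vector $w^\perp$ of $g_\epsilon p$. That vector pairs with $g_\epsilon\Omega_0$ to give $m(g_\epsilon p)$, which exceeds $m(p)/2$ by (5.1). So its squared norm is at least $m(p)^2/8$. Thus $|W_*|\ge c$, proving the claim.

Apply (ii) to these unit points. Each remains negative for nearby $\epsilon'$. Points in distinct wells remain in distinct wells, because their angle stays close to $\pi$ and (iii) applies. These estimates are uniform for $\epsilon,\epsilon'\ge\epsilon_0$. So having a well, and having two distinct wells, are both independent of $\epsilon$.

Finally, take $\epsilon$ small. By Lemma 5.2 and (i), there is a well. Let $W$ be any unit point with $h_\epsilon(W)\le-c$. Then $\ell(W)\le-c/2$. By (i), the point $i\operatorname{Im}W$ of the same closed chamber lies in the same well.

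Lemma 5.4 connects the normalizations of all these purely imaginary points through points with $\ell\le-c/2$. Along these paths $h_\epsilon<0$ by (i). So there is only one well. ∎

## 6. Proof of Theorem 1

Fix $\Phi\in\operatorname{Aut}\mathcal D$ and a very ample class $H$ with $H^2=2n$ large. For an integer $k$, choose:

* distinct smooth curves $C_1,\dots,C_k\in|H|$, no three through a point;
* line bundles $L_j$ on $C_j$ with $H^*(L_j)=0$;
* disjoint sets $\Gamma_1,\dots,\Gamma_k$ of $n+1$ points, missing the curves.

Put $E=\Phi\big(\bigoplus_j(L_j\oplus I_{\Gamma_j})\big)$ and $c_0=k\sqrt{2n}$.

The classes $v(L_j)=(0,H,0)$ and $v(I_{\Gamma_j})=(1,0,-n)$ are orthogonal, and both have square $2n$. There are no Homs of any degree between an $L_i$ and an $I_{\Gamma_j}$. Distinct summands of the same kind have only $\operatorname{Ext}^1$. Hence
$$e(E,E)=2c_0^2+8k\le3c_0^2,\qquad e(E,\Phi\mathcal O_x)\le k+4\quad(x\in X).\tag{6.1}$$

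Let $f_1,f_2$ be the images of the two classes under $\Phi$, divided by $\sqrt{2n}$. They form an orthonormal basis of a plane $P_0$. No root is orthogonal to $P_0$, since $H$ is ample and $n\ge2$.

For an orthonormal frame of $P$, put $b(P)=|Z_P(f_1)|+|Z_P(f_2)|$. This is a proper function on $\mathbb D$, with minimum $2$ attained only at $P_0$. The triangle inequality gives
$$m\ge c_0\,b(P),\qquad\sum_i|(x,v_i)|\ge c_0\quad\text{for every unit }x\in P.\tag{6.2}$$

**Step 1: Proposition 5.1 applies at every point of type $A_2$.** Let $v=v(\Phi\mathcal O_x)$. It is isotropic, and $|Z_{P_0}(v)|=1/\sqrt{2n}$. The set $\{b\le5\}$ lies within a distance of $P_0$ that is independent of $n$. On this set, therefore, $|Z_P(v)|=O(n^{-1/2})$.

A root $\delta\perp P$ satisfies $|(\delta,v)|\le\sqrt2\,|Z_P(v)|$. For large $n$ this forces $\delta\perp v$. Such roots cannot span $P^\perp$, because $v\notin P$. Fix such an $n$. At every point of type $A_2$ we then have $b>5$, so $m^2>25c_0^2>8e(E,E)$.

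**Step 2: $m$ attains its minimum on $\widehat{\mathbb D}$.** Take a minimizing sequence of interior points $q_l$. By (6.2), we may assume that their images converge to some $P\in\mathbb D$. The ball in Lemma 3.1 depends only on the frame of $P$ and a mass bound.

So for large $l$ there are points $p_l$ over $P$ with $m(p_l)\le(1+o(1))\,m(q_l)$. The numbers $m(p_l)$ are bounded sums of the numbers $|Z_P(v')|$ for heavy classes $v'$. They therefore lie in a finite set, and the infimum is attained.

**Step 3: the minimum is unique.** Suppose there are two minima, and join them by a geodesic. By (2.4), (6.2) and Corollary 4.4, $(m^2)''\ge2c_0^2$ away from the finitely many points of type $A_2$ on it. At those points $m$ is continuous along the geodesic, with one-sided derivatives given by $h$.

The maximum along the geodesic is therefore attained at a point of type $A_2$ other than the endpoints. By strict convexity, both outward derivatives there are negative. The two directions make an angle $\pi$, contradicting Proposition 5.1.

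**Step 4: for large $k$, the minimum is an interior point.** By Proposition 5.1, the minimum $p$ is orthogonal. Minimality gives $w^\perp\in P_{\mathbb C}$ and $h_j\ge0$.

Let $m_i$ and $\psi_i$ be the limit masses and phases of the heavy factors, and put $\eta=\sum m_ie^{2\pi i\psi_i}$. Proposition 4.1 and (6.1) give
$$\tfrac12\big(m^2+|\eta|^2\big)=\sum_{i,j}m_im_j\cos^2\pi(\psi_i-\psi_j)=\langle w^\perp,w^\perp\rangle\le2c_0^2+8k .$$
With (6.2), this yields
$$b(P)^2\le4+\frac8{nk},\qquad|\eta|\le4\sqrt k .$$
Thus $P\to P_0$ as $k\to\infty$. Since $P_0\in\mathbb D_0$, the point $p$ is interior for large $k$. Let $\sigma\in\operatorname{Stab}^\dagger$ be a corresponding stability condition.

**Step 5: contractibility.** The deck group of
$$\widetilde{\mathbb D}_0\to\operatorname{Stab}^\dagger/\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$$
acts freely and preserves $m$. It fixes the unique minimum, so it is trivial. Hence $\operatorname{Stab}^\dagger$ is a bundle with contractible fibre over the contractible space $\widetilde{\mathbb D}_0$.

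**Step 6: $\Phi$ preserves $\operatorname{Stab}^\dagger$.** Since $w_\sigma(E)\in P_{\mathbb C}$, (2.3) and (6.1) give, for every $x\in X$,
$$k+4\ge\langle w(E),w(\Phi\mathcal O_x)\rangle\ge\tfrac12(m-|\eta|)\,m_\sigma(\Phi\mathcal O_x)\ge(c_0-2\sqrt k)\,m_\sigma(\Phi\mathcal O_x).$$
So $m_\sigma(\Phi\mathcal O_x)\le(1+o(1))/\sqrt{2n}$ as $k\to\infty$, uniformly in $x$.

On the other hand, the products of a stable class with $f_1$ and $f_2$ lie in $\mathbb Z/\sqrt{2n}$, and are not both zero. By condition 1 of Section 3, every $\sigma$-stable object has mass at least $\frac34/\sqrt{2n}$ once $P$ is close to $P_0$. Hence, for large $k$, every $\Phi\mathcal O_x$ is $\sigma$-stable.

Their phases agree modulo $2$. Choose a $\sigma$-stable object $F$ such that $\Phi^{-1}F$ has nonzero rank. By semicontinuity, there is an $l$ with $\operatorname{Hom}^l(F,\Phi\mathcal O_x)\ne0$ for all $x$. All the phases then lie in the open interval $(\phi(F)-l,\phi(F)-l+2)$, so they are equal.

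By (F1), $\Phi^{-1}\sigma\in\operatorname{Stab}^\dagger$. Thus $\Phi$ preserves $\operatorname{Stab}^\dagger$. The exact sequence now follows from [Br, Theorem 1.1] and [HMS2]. ∎
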